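\documentclass{amsart}
\usepackage{amsmath,amssymb,enumerate}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\coker}{\operatorname{coker}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{s}[theorem]{}

\begin{document}

\title[Liaison classes of bounded multiplicity]{Even liaison classes of ideals of bounded multiplicity over a Gorenstein ring: with applications to Cohen-Macaulay representation type}
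\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(A,\m,k)$ be a Gorenstein local ring of dimension $d\geq 2$. We determine when the codimension two Cohen-Macaulay ideals of bounded multiplicity lie in finitely many even liaison classes. If $k$ is infinite and $d\geq 3$, this happens exactly when $\widehat A$ has finite Cohen-Macaulay type. This proves a conjecture of Puthenpurakal for $d\geq3$. For $d=2$ the conjecture fails, and we find all the exceptions. As an application, if $k$ is uncountable and $A$ has countable Cohen-Macaulay type, then $\widehat A$ is a hypersurface. We also show that finiteness can fail for a simple singularity in codimension three, while in a regular local ring containing a field the Cohen-Macaulay ideals of any fixed codimension $c\geq2$ form a single even liaison class.
\end{abstract}

\maketitle

\section{Introduction}

Let $(A,\m,k)$ be a Gorenstein local ring of dimension $d\geq 2$, with completion $\widehat A$. As in \cite{Pu}, a \emph{Gorenstein ideal} is a perfect ideal $\q$ such that $A/\q$ is Gorenstein. Proper ideals $I,J$ are \emph{linked} if $I=(\q:J)$ and $J=(\q:I)$ for some Gorenstein ideal $\q$. They are \emph{evenly linked} if they are joined by an even number of links. For $2\leq c\leq d$ and $m\geq 1$ put
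\[
\mathcal C^c_m=\{I \mid I \text{ is a Cohen-Macaulay ideal of codimension } c \text{ and } e(A/I)\leq m\},
\]
where $e$ denotes multiplicity. We say that $A$ satisfies $(L_c)$ if each of the sets $\mathcal C^c_m$ meets only finitely many even liaison classes.

Puthenpurakal \cite[Theorem 1.6]{Pu} proved $(L_2)$ for simple hypersurface singularities over an uncountable algebraically closed field of characteristic different from $2$, and conjectured the converse. The journal version of that paper allows Henselian rings of finite representation type, still with uncountable residue field. Our main result decides $(L_2)$ for every Gorenstein local ring.

We abbreviate Cohen-Macaulay to CM and maximal Cohen-Macaulay to MCM. A ring has \emph{finite} (or \emph{countable}) \emph{CM type} if it has finitely (or countably) many indecomposable MCM modules up to isomorphism. We say that it has \emph{bounded punctured type} if there is a bound on the number of generators of those indecomposable MCM modules which are free on the punctured spectrum. Regular rings count as hypersurfaces and as isolated singularities.

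\begin{theorem}\label{main}
Let $(A,\m,k)$ be a Gorenstein local ring of dimension $d\geq2$.
\begin{enumerate}[\rm (1)]
\item If $k$ is infinite and $d\geq 3$, then $(L_2)$ holds if and only if $\widehat A$ has finite CM type.
\item If $k$ is infinite and $d=2$, then $(L_2)$ holds if and only if $\widehat A$ has bounded punctured type. When $\widehat A$ is an isolated singularity, this is equivalent to finite CM type.
\item If $k$ is finite, then $(L_2)$ holds if and only if $d=2$ or $\widehat A$ is an isolated singularity.
\end{enumerate}
\end{theorem}

In the setting of the conjecture the answer is an explicit list. The conjecture is true for $d\geq 3$ and has exactly two exceptions for $d=2$.

\begin{corollary}\label{list}
Suppose $A$ contains a field and $k$ is algebraically closed of characteristic different from $2$. Then $(L_2)$ holds if and only if $\widehat A$ is regular, is a simple hypersurface singularity, or is isomorphic to one of
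\[
k[[x,y,z]]/(x^2+y^2),\qquad k[[x,y,z]]/(x^2+y^2z).
\]
\end{corollary}

\noindent\emph{Application to representation type.} The necessity in Theorem \ref{main} requires infinite families of MCM modules over rings for which no classification is available. We obtain the following.

\begin{theorem}\label{families}
Let $d\geq 2$ and let $k$ be infinite. Suppose that $\widehat A$ is not a hypersurface, or that it is an isolated singularity of infinite CM type. Then for some $n$ there are at least $|k|$ non-isomorphic indecomposable MCM $A$-modules of multiplicity $n$.
\end{theorem}

For $d\geq2$ and $k$ uncountable, this proves the folklore conjecture that a Gorenstein ring of countable CM type is a hypersurface; see \cite{KLT}, and \cite{St} for the graded one-dimensional case. Under the same assumptions it shows that a complete Gorenstein isolated singularity of countable type has finite type, which is the Gorenstein case of a question of Huneke and Leuschke \cite{HL}. The existence of one infinite family of fixed multiplicity is the base case of the second Brauer-Thrall conjecture. For isolated hypersurface singularities it was known under assumptions on the ground field \cite{Di,PR}; see the survey \cite{LW2}. Comparing the number of modules with $|k|$ also appears in \cite{Sv}.

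\smallskip
\noindent\emph{Higher codimension.} One may ask whether Theorem \ref{main} holds for every $c$. The necessary conditions persist, but they are no longer sufficient.

\begin{theorem}\label{higher}
Let $2\leq c\leq d$.
\begin{enumerate}[\rm (1)]
\item Suppose $k$ is infinite and $(L_c)$ holds. Then $\widehat A$ has bounded punctured type, and it has finite CM type if $c<d$.
\item If $k$ is an infinite field, the simple singularity $k[[x,y,z,w]]/(xy-zw)$ does not satisfy $(L_3)$.
\item If $A$ is regular and contains a field, then any two CM ideals of codimension $c$ are evenly linked.
\end{enumerate}
\end{theorem}

By (3), every such ideal is in the liaison class of a complete intersection. This is the local equicharacteristic case of the glicci conjecture, which originates in \cite{KMMNP}. The closest earlier work is due to Somasundaram \cite{So}. Over infinite fields he proved the conjecture for $\m$-primary ideals, and for homogeneous ideals which are monomial or of dimension at most two. He also gave counterexamples to its analogue over singular rings. As he does, we reduce to codimension two and use the filtration method of Casanellas, Drozd and Hartshorne \cite{CDH}. The additional ingredient here is K-theory. We do not treat the graded or mixed characteristic cases of that conjecture, and for $c\geq3$ we do not classify the singular rings satisfying $(L_c)$.

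Section 2 contains preliminaries, and Section 3 translates $(L_c)$ into statements about modules. Section 4 treats rings which are not hypersurfaces. Section 5 proves a specialization lemma, which is applied to hypersurfaces in Section 6. Theorems \ref{main} and \ref{families} and Corollary \ref{list} are proved in Section 7, and Theorem \ref{higher} in Section 8.

\section{Some preliminaries on the stable category and on linkage}

Modules are finitely generated over the ring in question. We write $\ell$, $\mu$ and $\beta_i$ for length, number of generators and Betti numbers.

\begin{s}\label{stable}
Let $\T=\T(A)$ be the stable category of MCM modules, with shift $[1]=\Omega^{-1}$. We identify it with the bounded derived category modulo perfect complexes \cite{Bu}. Every module is then an object of $\T$, isomorphic to its MCM approximation, and it is zero in $\T$ exactly when it has finite projective dimension. We write $M\simeq N$ for isomorphism in $\T$. The natural map
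\[
\Ext^i_A(M,N)\to\Hom_\T(M,N[i])
\]
respects composition and is bijective for $i>d$. If $M$ is MCM, it is bijective for $i\geq1$ and surjective for $i=0$.

The modules $\Hom_\T(M,N)$ are finitely generated and commute with localization and completion. Moreover $M\simeq N$ if and only if $\widehat M\simeq\widehat N$. If $A$ is complete, $\T$ has the Krull-Schmidt property. Let $\T_0\subseteq\T$ consist of the objects represented by MCM modules free on the punctured spectrum. It contains all modules of finite length.
\end{s}

\begin{s}\label{ann}
The \emph{stable annihilator} of $N$ is $\fa(N)=\operatorname{ann}\End_\T(N)$. It contains $\operatorname{ann}N$ and kills all morphisms to and from $N$ in $\T$. The cone of a zero morphism splits, so for an $N$-regular sequence $\bx=x_1,\dots,x_r$ in $\fa(N)$ induction gives
\begin{equation}\label{split}
N/\bx N\simeq\bigoplus_{i=0}^r N[i]^{\binom ri}.
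\end{equation}

Suppose $A$ is a complete isolated singularity. By Aoki's theorem that quasi-excellent rings of finite dimension have strongly generated bounded derived categories \cite{Ao}, there are $G$ and $n$ such that every object of $\T$ is a summand of an $n$-fold extension of sums of shifts of $G$. Then $\fa(G)^n\subseteq\fa(N)$ for all $N$. So \emph{one power of $\m$ lies in every stable annihilator}.
\end{s}

\begin{s}\label{link}
Let $I$ be a CM ideal of codimension $c$, and let $\q\subsetneq I$ have codimension $c$ and Gorenstein quotient. Then $J=(\q:I)$ is CM of codimension $c$, we have $I=(\q:J)$, and $I/\q\cong\Ext^c_A(A/J,A)$; see \cite{PS}. If $\q$ is perfect, it follows that $A/I\simeq\Ext^c_A(A/J,A)[1]$. Hence evenly linked CM ideals $I,I'$ satisfy $A/I\simeq A/I'$, a special case of \cite[Theorem 13]{MS}.
\end{s}

\begin{lemma}\label{betti}
If $N$ is a CM module, then $\beta_i(N)\leq e(N)\beta_i(k)$ for all $i$.
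\end{lemma}

\begin{proof}
We may extend the residue field so that it is infinite. There is then an $N$-regular sequence $\bx$ with $\ell(N/\bx N)=e(N)$. Elements of $\m$ kill $\Tor_i(N,k)$, so $\beta_i(N)\leq\beta_i(N/\bx N)$. Now use a composition series of $N/\bx N$.
\end{proof}

\section{Ideals and their classes in the stable category}

We first prove the converse of \ref{link} in codimension two. This is Rao's correspondence. It is due to Herzog and K\"uhl \cite{HK} for domains with infinite residue field, and the domain hypothesis is removed in \cite{So}. We need arbitrary residue fields, so we include a version of the classical argument.

\begin{s}\label{avoid}
Call a prime \emph{small} if it has height at most one. Let $\fb$ be a proper ideal of height at least two. Given finitely many small primes $\p_i$, choose $x\in\fb$ outside all of them. The powers of $x$ are distinct modulo each $\p_i$. So finitely many nonzero polynomials over the fields $\kappa(\p_i)$ can be made simultaneously nonzero by substituting elements of $\fb$. In particular, for $s_0$ in a module $M$, some element of $s_0+\fb M$ avoids any finite collection of proper subspaces of the spaces $M\otimes\kappa(\p_i)$.
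\end{s}

\begin{lemma}\label{basic}
Let $E_1,E_2$ be quotients of $M$ which are free of rank two at all small primes, and let $s_0\in M$. Then some $s\in s_0+\fb M$ is nonzero in $E_j\otimes\kappa(\p)$ for $j=1,2$ and all small $\p$. If $u_j\in E_j$ is nonzero in the fibres at the minimal primes, we may also take $s$ independent of $u_j$ in those fibres.
\end{lemma}

\begin{proof}
Choose $s'\in s_0+\fb M$ with the required properties at the minimal primes. It vanishes in $E_1$ or $E_2$ at only a finite set $P$ of small primes. Choose $s''\in\fb M$ which, in both $E_j$, is nonzero at $P$ and independent of $s'$ at the minimal primes. Then $s',s''$ are independent at all but finitely many small primes, and they never vanish together. So $s=s'+as''$ works provided $a$ avoids finitely many values at finitely many small primes. This is possible by \ref{avoid}.
\end{proof}

\begin{s}\label{bourbaki}
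A CM ideal $I$ of codimension two has depth $d-1$, so its MCM approximation has the form $0\to A^r\to M\to I\to0$. This sequence trivializes $\bigwedge^{r+1}M$ off $V(I)$. As $I$ has grade two, we get a map $\det\colon\bigwedge^{r+1}M\to A$ which is bijective at small primes.

Call $\bs=(s_1,\dots,s_r)\in M^r$ \emph{good} if its entries are independent in $M\otimes\kappa(\p)$ for all small $\p$, and put $I_\bs=\det(\bs,M)$. For good $\bs$ the depth lemma shows that $M/\sum As_i$ has no embedded primes. Its map to $A$ is bijective at small primes, hence injective. So
\[
0\to A^r\xrightarrow{\ \bs\ }M\to I_\bs\to0
\]
is exact. If $I_\bs$ is proper, for instance if some $s_i$ lies in $\m M$, it is therefore CM of codimension two. Isomorphic ideals of grade two are equal. Hence if $0\to A^r\xrightarrow{\bs}M\to J\to0$ is exact with $J$ of codimension two, then $\bs$ is good and $J=I_\bs$.
\end{s}

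\begin{theorem}\label{rao}
Let $I,J$ be CM ideals of codimension two with $A/I\simeq A/J$. Then $I$ and $J$ are evenly linked by complete intersections.
\end{theorem}

\begin{proof}
After adding free summands, the approximations of $I$ and $J$ have the same middle term $M$. So $I=I_\bs$ and $J=I_{\bs'}$ for good tuples $\bs,\bs'$. We replace the entries of both tuples, one position at a time, by common elements of $\m M$. At each step we use Lemma \ref{basic}, taking for $E_1,E_2$ the quotients of $M$ by the entries being kept, and for $u_1,u_2$ the entries being removed. The tuples stay good and finally coincide. So it suffices to treat one replacement of an entry $u$ by an entry $v$.

Let $\langle x,y\rangle$ be the determinant of the kept entries together with $x,y$. The two ideals are $I_u=\langle u,M\rangle$ and $I_v=\langle v,M\rangle$. By construction $a=\langle u,v\rangle\in I_u\cap I_v$ is a non-zerodivisor. By \ref{avoid} there is $z\in\m M$ such that $b=\langle u,z\rangle$ and $b'=\langle v,z\rangle$ are non-zerodivisors on $A/(a)$. The Pl\"ucker identity
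\[
b\langle v,x\rangle-b'\langle u,x\rangle=a\langle z,x\rangle
\]
holds at the minimal primes, hence in $A$. Thus in $A/(a)$ we have $bI_v=b'I_u$, and
\[
(b:I_u)=(bb':b'I_u)=(bb':bI_v)=(b':I_v).
\]
The inclusions $(a,b)\subset I_u$ and $(a,b')\subset I_v$ are strict, since $b\in\m I_u$ and $b'\in\m I_v$. So $I_u$ and $I_v$ are linked to the same ideal.
\end{proof}

Next we pass from modules to ideals without losing control of the multiplicity.

\begin{lemma}\label{toideal}
Let $Q$ be generated by a regular sequence of length $c\geq2$.
\begin{enumerate}[\rm (1)]
\item Let $N$ be zero or MCM over $A/Q$, and let $n\geq\max\{2,\mu(N)\}$. There is a CM ideal $I$ with $Q^n\subseteq I\subseteq Q^{n-1}$ and $Q^{n-1}/I\cong N$. It satisfies $A/I\simeq N$ and $e(A/I)\leq\binom{n+c-1}{c}e(A/Q)$.
\item Suppose $QL=0$, $e(A/Q)\leq b$, and $\beta_i(L)\leq b$ for $i\leq d$. Then $L[c-d]\simeq A/I$ for some $I\in\mathcal C^c_m$, where $m$ depends only on $b$ and $d$.
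\end{enumerate}
\end{lemma}

\begin{proof}
(1) The module $Q^{n-1}/Q^n$ is free over $A/Q$ of rank at least $n$, so it maps onto $N$. Let $I/Q^n$ be the kernel. We get $0\to N\to A/I\to A/Q^{n-1}\to0$, and the last term is perfect of codimension $c$. Finally $e(A/I)\leq e(A/Q^n)$.

(2) Let $N$ be the $(d-c)$th syzygy of $L$ over $A/Q$. It is zero or MCM over $A/Q$, and $N\simeq L[c-d]$. The coefficientwise inequality of Poincar\'e series $P^{A/Q}_L(t)\preceq P^A_L(t)/(1-t^2)^c$, see \cite[\S3.3]{Av}, bounds $\mu(N)$. Apply (1).
\end{proof}

Consider the following condition, which is unchanged by completion:
\begin{enumerate}
\item[$(F)$] for each $m$, the modules of length at most $m$ fall into finitely many isomorphism classes in $\T$.
\end{enumerate}

\begin{proposition}\label{necessary}
If $(L_c)$ holds, then $(F)$ holds. If moreover $c<d$, then $\widehat A$ is an isolated singularity.
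\end{proposition}

\begin{proof}
The modules of length at most $m$ have bounded Betti numbers in degrees at most $d$, and they are all killed by a fixed regular sequence of length $c$ in $\m^m$. So $(F)$ follows from Lemma \ref{toideal}(2) and \ref{link}.

Let $c<d$, and suppose $\widehat A_\p$ is singular for a prime $\p$ with $\dim\widehat A/\p=1$. Put $N=\widehat A/\p$, choose $x\in\m\widehat A\setminus\p$, and set $L_n=N/x^nN$. The module $H=\End_{\T(\widehat A)}(N)$ is nonzero at $\p$, and $H/x^nH$ embeds in $\Hom_{\T(\widehat A)}(N,L_n)$. These lengths are unbounded, so the finite length modules $L_n$ represent infinitely many classes in $\T$.

On the other hand $\beta_i(L_n)\leq\beta_i(N)+\beta_{i-1}(N)$. Fix parameters $y_1,\dots,y_d$ of $\widehat A$ with $y_1,\dots,y_c\in\p$. For each $n$, approximate them closely by $y_i'\in A$. Then $(y_1',\dots,y_d')\widehat A=(y_1,\dots,y_d)$, and $Q=(y_1',\dots,y_c')$ kills $L_n$. Also $e(A/Q)\leq\ell(\widehat A/(y_1,\dots,y_d))$, independently of $n$. By Lemma \ref{toideal}(2) and \ref{link}, $(L_c)$ fails.
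\end{proof}

\section{Rings which are not hypersurfaces}

In this section $\widehat A$ is not a hypersurface. Put $\E=\Ext^*_A(k,k)$ and $\widehat\E=\bigoplus_i\Hom_\T(k,k[i])$. The algebra $\E$ is the universal enveloping algebra of a graded Lie algebra $\pi$, and $\dim_k\pi^2$ is the number of relations in a minimal Cohen presentation of $\widehat A$; see \cite[\S\S7.1, 10.2]{Av}. So there are linearly independent $\chi_1,\chi_2\in\pi^2$. The use of this structure to study $\widehat\E$ comes from \cite{AV}.

\begin{lemma}\label{pbw}
The Betti numbers of $k$ are unbounded, and $1\notin\widehat\E^{1}\widehat\E^{-1}+\widehat\E^{-1}\widehat\E^{1}$.
\end{lemma}

\begin{proof}
Order a homogeneous basis of $\pi$ with $\chi_2$ first and $\chi_1$ last. By the Poincar\'e-Birkhoff-Witt theorem the ordered monomials, with exponents at most one on odd elements, form a basis of $\E$. In particular the elements $\chi_2^i\chi_1^j$ are independent, which proves the first claim. Also, left multiplication by $\chi_2$ and right multiplication by $\chi_1$ are injective, and $\chi_2^n\E\cap\E\chi_1^n$ is zero in degrees below $4n$.

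Let $h\in\widehat\E^{-1}$ and $2n-1>d$. By \ref{stable}, $h\chi_1^n$ and $\chi_2^nh$ lie in $\E^{2n-1}$. The element $\chi_2^n(h\chi_1^n)=(\chi_2^nh)\chi_1^n$ lies in $\chi_2^n\E\cap\E\chi_1^n$ and has degree $4n-1$, so it is zero. Hence $h\chi_1^n=0=\chi_2^nh$. It follows that $\chi_2^n\gamma\chi_1^n=0$ for every $\gamma\in\widehat\E^{1}\widehat\E^{-1}+\widehat\E^{-1}\widehat\E^{1}$. But $\chi_2^n\chi_1^n\neq0$.
\end{proof}

\begin{lemma}\label{ulrich}
Let $N\neq0$ be a module and $y\in\m$ an $N$-regular element with $\m N=yN$. Then $y\notin\fa(N/y^2N)$.
\end{lemma}

\begin{proof}
Suppose $y\in\fa(N/y^2N)$. Put $H=\End_\T(N)$. Since $H/y^2H$ embeds in $\Hom_\T(N,N/y^2N)$, we get $yH=y^2H$. By Nakayama's lemma $yH=0$. So the triangle
\[
N\xrightarrow{y}N\xrightarrow{p}V\xrightarrow{\delta}N[1],\qquad V=N/yN\cong k^e,
\]
splits. Choose $r\colon V\to N$ and $s\colon N[1]\to V$ with $rp=1$, $\delta s=1$ and $pr+s\delta=1$. Suppressing shifts, $D=p\delta$ and $h=sr$ are $e\times e$ matrices over $\widehat\E^1$ and $\widehat\E^{-1}$ respectively. We have $Dh+hD=pr+s\delta=1$. A diagonal entry of this equation contradicts Lemma \ref{pbw}.
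\end{proof}

\begin{theorem}\label{nonhyp}
If $k$ is infinite, there are $|k|$ modules of length $2e(A)$ which are pairwise non-isomorphic in $\T$.
\end{theorem}

\begin{proof}
Let $x_1,\dots,x_{d-1},y$ generate a reduction of $\m$. For $\lambda\in A$ put
\[
R_\lambda=A/(x_1-\lambda y,x_2,\dots,x_{d-1}).
\]
This is a one-dimensional CM ring in which $y$ generates a reduction of the maximal ideal. For large $n$ the ideal $N_\lambda=\m^nR_\lambda$ satisfies $\m N_\lambda=yN_\lambda$ and $\ell(N_\lambda/yN_\lambda)=e(A)$. So $L_\lambda=N_\lambda/y^2N_\lambda$ has length $2e(A)$, and $x_1-\lambda y\in\fa(L_\lambda)$. If $L_\lambda\simeq L_{\lambda'}$ with $\lambda-\lambda'$ a unit, then $y\in\fa(L_\lambda)$. This is impossible by Lemma \ref{ulrich}.
\end{proof}

\section{A specialization lemma}

In this section $(B,\m,k)$ is an Artinian local ring and $C=B((t))$. Then $C$ is flat over $B$ and local with maximal ideal $\m C$. Its residue field $K=k((t))$ is separable over $k$. We specialize $C$-modules to $B$-modules of bounded length. The idea of obtaining families from generic modules is due to Crawley-Boevey \cite{CB}.

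Call a local $B$-algebra \emph{admissible} if it is flat and essentially of finite type, its maximal ideal is generated by $\m$, and its residue field is separable over $k$. Lifting a separating transcendence basis shows that such an algebra is finite \'etale over some $B(T)=B[T_1,\dots,T_s]_{\m B[T]}$. So it is formally smooth over $B$, and admissible algebras over a quotient of $B$ lift to $B$. A local $B$-algebra map from an admissible algebra to $C$ is flat, hence injective.

The next lemma is related to the Artinian step in Popescu's desingularization theorem. It is immediate when $B$ contains a field.

\begin{lemma}\label{admissible}
Every finite subset of $C$ lies in an admissible subalgebra.
\end{lemma}

\begin{proof}
We use induction on $\ell(B)$, the case $B=k$ being clear. Choose $0\neq\epsilon\in\m$ with $\epsilon\m=0$, and let bars denote reduction modulo $\epsilon$. We write $K_i$ for the residue field of an admissible algebra $C_i$. Two $B$-algebra maps $C_i\to C$ which agree modulo $\epsilon$ differ by $\epsilon\partial$ for a $k$-derivation $\partial\colon K_i\to K$, and adding any such $\epsilon\partial$ gives another $B$-algebra map.

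Choose an admissible $\bar C_0\subseteq\bar C$ containing the images of the given elements, and lift it to $\iota_0\colon C_0\to C$. The given elements differ from elements of $\iota_0(C_0)$ by $\epsilon e_1,\dots,\epsilon e_r$ with $e_i\in K$. It suffices to find an admissible subalgebra containing $\iota_0(C_0)$ whose residue field contains the $e_i$.

By induction choose an admissible $\bar C_1\supseteq\bar C_0$ in $\bar C$ with $e_i\in K_1$. Choose it so that the finite-dimensional space of derivations $K_0\to K$ which extend to $K_1$ is as small as possible. Lift the inclusions to $\iota_{01}\colon C_0\to C_1$ and $\iota_1\colon C_1\to C$. Then $\iota_0=\iota_1\iota_{01}+\epsilon\partial$ for some $\partial$.

Next choose $\bar C_2\supseteq\bar C_1$ with $\partial(K_0)\subseteq K_2$, and lifts $\iota_{12},\iota_2$. Then $\iota_1=\iota_2\iota_{12}+\epsilon\partial'$ for some $\partial'$. By minimality, $\partial'|_{K_0}$ extends to a derivation $\partial''\colon K_2\to K$. Now
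\[
\iota_0=(\iota_2+\epsilon\partial'')\circ(\iota_{12}\iota_{01}+\epsilon\partial),
\]
so the image of $\iota_2+\epsilon\partial''$ is the required subalgebra.
\end{proof}

\begin{proposition}\label{specialize}
Let $k$ be infinite and let $G$ be a $C$-module. There is an integer $\delta\geq1$ with the following property. Given fewer than $|k|$ pairs $(F,i)$, where $F$ is a complex of finite free $B$-modules and $i\in\mathbb Z$, there is a $B$-module $L$ such that
\[
\ell_B(L)=\delta\,\ell_C(G)\quad\text{and}\quad \ell_BH_i(F\otimes L)=\delta\,\ell_CH_i(F\otimes G)\ \text{ for each pair.}
\]
\end{proposition}

\begin{proof}
By Lemma \ref{admissible}, $G=G_0\otimes_{C_0}C$ for a module $G_0$ over an admissible subalgebra $C_0$. This base change is flat and preserves lengths. Let $C_0$ be finite \'etale of degree $\delta$ over $B(T)$. Restriction to $B(T)$ multiplies lengths by $\delta$. Write $G_0=\Lambda\otimes_{B[T]}B(T)$ for a $B[T]$-module $\Lambda$.

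Let $H$ be any $B[T]$-module. There is $0\neq g\in k[T]$ such that all $\m^jH/\m^{j+1}H$ become free over $k[T]_g$. If $a\in B^s$ and $g(\bar a)\neq0$ in $k$, then $T-a$ is a regular sequence on these free modules. Hence
\[
\ell_B(H/(T-a)H)=\ell_{B(T)}(H\otimes B(T)).
\]
The length of $H_i(F\otimes-)$ is determined by the length of the module and the lengths of the cokernels of two differentials. Cokernels commute with base change. So we apply the formula to $\Lambda$ and to these cokernels in $F\otimes\Lambda$. Fewer than $|k|$ hypersurfaces cannot cover $k^s$, so one $a$ works for all of them. Take $L=\Lambda/(T-a)\Lambda$.
\end{proof}

\section{Hypersurfaces}

In this section $A$ is a complete hypersurface. We identify indecomposable objects of $\T_0$ with non-free indecomposable MCM modules. We prove the following.

\begin{theorem}\label{hyp}
\begin{enumerate}[\rm (1)]
\item If $A$ has bounded punctured type, then for each $r$ there are only finitely many indecomposable $Z\in\T_0$ with $\m^r\subseteq\fa(Z)$. Moreover $(F)$ holds.
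\item If $A$ does not have bounded punctured type and $k$ is infinite, then for some $m$ the modules of length $m$ represent at least $|k|$ classes in $\T$.
\end{enumerate}
\end{theorem}

\begin{s}\label{ar}
By \cite{Ei}, $[2]$ is isomorphic to the identity, and an MCM module without free summands has constant Betti numbers. Every indecomposable $Z\in\T_0$ has an Auslander-Reiten (AR) triangle
\[
\tau Z\to E_Z\to Z\xrightarrow{w}\tau Z[1],\qquad \tau=[d-2];
\]
see \cite[Chapter 3]{Yo}. Note that $\tau^2Z\simeq Z$. For $Z\in\T_0$ and $U\in\T$ put
\[
h(Z,U)=\ell\Hom_\T(Z,U\oplus U[1]).
\]
If $Z$ is MCM and $U$ is a module, this equals $\ell\Ext^1_A(Z,U)+\ell\Ext^2_A(Z,U)$. In each variable, $h$ is invariant under shifts and subadditive on triangles.

For indecomposable $Z$ we have $h(Z,k)=2\mu(Z)$. Put
\[
\Delta_Z(U)=2h(Z,U)-h(E_Z,U).
\]
By the long exact sequence, $\Delta_Z(U)$ is the sum of the lengths of the images of the maps which $w$ and $w[-1]$ induce on $\Hom_\T(-,U\oplus U[1])$. Hence \emph{$\Delta_Z(U)\geq0$, with strict inequality exactly when $Z$ or $Z[1]$ is a summand of $U$.}
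\end{s}

\begin{s}\label{graph}
Form the graph whose vertices are the $\tau$-orbits of indecomposables in $\T_0$. For $Z\in O$, let $a_{OO'}$ be the number of indecomposable summands of $E_Z$ in $O'$. Then $a_{OO'}\neq0$ if and only if $a_{O'O}\neq0$. A function $g$ is \emph{subadditive} if $2g(O)\geq\sum_{O'}a_{OO'}g(O')$ for all $O$, and \emph{additive} if equality always holds.

We use the theorem of Happel, Preiser and Ringel \cite{HPR}: a connected valued graph without loops which has a positive integer-valued function that is subadditive but not additive is a finite Dynkin diagram or $A_\infty$. On the component of $Z$, the function $h(-,k\oplus Z)$ is of this kind. If a component has a loop, we apply the theorem to its bipartite double cover. This cover is connected, has no loops, and has an involution without fixed vertices. So it is not $A_\infty$, and it must be Dynkin.

Dynkin diagrams have nonsingular Cartan matrices. Thus \emph{every component is either finite with no nonzero additive function, or of type $A_\infty$.}

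In a component of type $A_\infty$, number the orbits $O_1,O_2,\dots$, choose $Z_n\in O_n$, and put $Z_0=0$. For any $U$ the sequence $g(n)=h(Z_n,U)$ is non-negative and concave, with $g(0)=0$. Its successive differences are therefore non-negative and non-increasing. Taking $U=Z_n$ and $U=k$ gives the following.
\begin{enumerate}[\rm (a)]
\item $h(Z_n,Z_n)\geq n$, because the difference drops strictly at $n$.
\item If $\mu$ is unbounded on the component, then $\mu(Z_n)\geq n$ for all $n$.
\end{enumerate}
If $\mu$ is bounded on a component of either kind, it is not additive there. By \ref{ar} that component contains a summand of $k\oplus k[1]$. Hence:
\begin{enumerate}[\rm (c)]
\item[(c)] There are only finitely many components on which $\mu$ is bounded.
\end{enumerate}
\end{s}

\begin{proof}[Proof of Theorem \ref{hyp}(1)]
By (c) there are finitely many components. Fix a system of parameters $\bx$ in $\m^r$. If $\m^r\subseteq\fa(Z)$, then $Z$ is a summand of $Z/\bx Z$ in $\T$ by \eqref{split}. So
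\[
h(Z,Z)\leq\ell(Z/\bx Z)\,h(Z,k)\leq2\mu(Z)^2\ell(A/(\bx)).
\]
The right side is bounded. By (a), each component contains only finitely many such $Z$.

If $\ell(L)\leq m$, then every indecomposable summand $Z$ of $L$ in $\T$ satisfies $\m^m\subseteq\fa(Z)$. The number of these summands is at most $h(L,k)\leq m\,h(k,k)$. This proves $(F)$.
\end{proof}

For part (2) we turn a component of type $A_\infty$ into a formal deformation. This adapts the construction of generic modules from tubes over Artin algebras; see \cite{Kr}.

\begin{lemma}\label{tube}
Given a component of type $A_\infty$, there is an MCM $A[[t]]$-module $\M$ such that, for each $n\geq1$, the $A$-module $W_n=\M/t^n\M$ is isomorphic in $\T$ to the sum of two members of $O_n$.
\end{lemma}

\begin{proof}
For $n\geq0$ and $j\in\mathbb Z/2$ we construct MCM modules $M_n^j$ and maps
\[
u\colon M_n^j\to M_{n+1}^j,\qquad p\colon M_{n+1}^j\to M_n^{j+1}.
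\]
Here $M_0^j=0$. For $n\geq1$ we require that $M_n^j\simeq\tau M_n^{j+1}$ represent a member of $O_n$, and that
\begin{equation}\label{mesh}
0\to M_n^j\xrightarrow{(u,p)}M_{n+1}^j\oplus M_{n-1}^{j+1}\xrightarrow{(p,-u)}M_n^{j+1}\to0
\end{equation}
be exact and induce an AR triangle. The modules may have free summands. Exactness says that the squares $pu=up$ are pullbacks and pushouts. So inductively each $u$ is injective with MCM cokernel, and each $p$ is surjective.

For $n=1$ take $M_1^0=Z_1$ and $M_1^1=\tau Z_1$, and let \eqref{mesh} be the AR sequences. Now let $n\geq2$, and assume the sequences with index less than $n$ have been constructed.

\emph{Claim.} If $i<n$ and $Y\in O_n$, every morphism $g\colon M_i^j\to Y$ in $\T$ factors through $u$.

This is trivial for $i=0$. For $i\geq1$, the morphism $g$ is not a split monomorphism, so $g=g_1u+g_2p$. By induction on $i$ we have $g_2=g_3u$. Then $g=(g_1+g_3p)u$, which proves the claim.

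Take an AR triangle $M_n^j\xrightarrow{a}E\xrightarrow{b}M_n^{j+1}$. The morphism $p\colon M_n^j\to M_{n-1}^{j+1}$ is irreducible in $\T$, so $p=ra$ for a split epimorphism $r$. Let $s$ be a section of $r$. Then $-bs$ is irreducible. By the claim $-bs=\theta u$, and irreducibility forces $\theta$ to be an automorphism of $M_n^{j+1}$ in $\T$. Replacing $b$ by $\theta^{-1}b$, we obtain
\[
ra=p,\qquad rs=1,\qquad bs=-u\qquad\text{in }\T.
\]

Realize the triangle by an exact sequence of MCM modules with ends $M_n^j$ and $M_n^{j+1}$. Since $b$ is onto, we can change $s$ by a map factoring through a free module so that $bs=-u$ holds for modules. Then
\[
(a,s)\colon M_n^j\oplus M_{n-1}^{j+1}\to E
\]
is injective with MCM cokernel $\coker u$. Maps to free modules extend along it, so we can change $r$ to make $ra=p$ and $rs=1$ hold for modules too. Put $M_{n+1}^j=\ker r$. This gives \eqref{mesh}. The module $M_{n+1}^j$ represents the summand of $E$ in $O_{n+1}$, and applying $\tau$ to the triangles shows that $M_{n+1}^j\simeq\tau M_{n+1}^{j+1}$.

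Put $W_n=M_n^0\oplus M_n^1$. Pasting the squares gives exact sequences
\[
0\to W_{i-n}\xrightarrow{u^n}W_i\xrightarrow{p^{i-n}}W_n\to0\qquad(i\geq n).
\]
Let $\M=\varprojlim(W_i,p)$, with $t$ acting by $u$. As the maps $p$ are onto, the limit sequences $0\to\M\xrightarrow{t^n}\M\to W_n\to0$ are exact. Thus $\M$ is $t$-adically complete, $t$ is regular on it, and $\M/t\M=W_1$. So $\M$ is finitely generated and MCM over $A[[t]]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hyp}(2)]
By (c), $\mu$ is unbounded on some component. Take $\M$ as in Lemma \ref{tube}, and put $A'=A[[t]]_{\m A[[t]]}$ and $\M'=\M\otimes A'$. The ring $A'$ is a hypersurface of dimension $d$, flat over $A$, with maximal ideal $\m A'$. For $A'$-modules $U$, define $h'(Z,U)$ and $\Delta'_Z(U)$ by the Ext formula in \ref{ar}, using lengths over $A'$.

Let $Z$ be an MCM module in $\T_0$ and $i\geq1$. Then $\Ext^i_A(Z,\M)$ is a finitely generated module over $(A/\m^r)[[t]]$ for some $r$. The long exact sequence for multiplication by $t^n$ gives
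\[
\ell\Ext^i_A(Z,W_n)=n\,\ell_{A'}\Ext^i_A(Z,\M')+O(1).
\]
The same formula holds for $\Tor_1^A(k,-)$. By (b) we have $\beta_1(W_n)\geq2n$, so $\M'$ is not free. For a fixed indecomposable $Z$, we have $\Delta_Z(W_n)=0$ for all large $n$. Hence $\Delta'_Z(\M')=0$ for every $Z$.

Since $W_1$ is free on the punctured spectrum, the non-free locus of $\M$ meets $V(t)$ only at the closed point. It therefore has dimension at most one, and so $\M'$ is free on the punctured spectrum of $A'$. Choose a system of parameters $\bx$ of $A$ lying in $\fa(\M')$. Put $B=A/(\bx)$ and $G=\M'/\bx\M'$, a module over $A'/(\bx)=B((t))$. By \eqref{split},
\[
\Delta'_Z(G)=2^d\Delta'_Z(\M')=0\ \text{ for all }Z,\qquad\text{and}\qquad\Tor^A_{d+1}(k,G)\neq0.
\]

Let $\delta$ be as in Proposition \ref{specialize}, and put $m=\delta\,\ell_{A'}(G)$. Suppose the modules of length $m$ represent fewer than $|k|$ classes in $\T$. Then the set $\Sigma$ of their indecomposable summands in $\T$ has fewer than $|k|$ elements. Apply Proposition \ref{specialize} to the complexes which compute $\Tor^A_{d+1}(k,-)$, $\Ext^i_A(Z,-)$ and $\Ext^i_A(E_Z,-)$ on $B$-modules, for $i=1,2$ and $Z\in\Sigma$. We obtain a module $L$ of length $m$ and infinite projective dimension with $\Delta_Z(L)=0$ for all $Z\in\Sigma$. So $L$ is nonzero in $\T$ and has no summand in $\Sigma$, a contradiction.
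\end{proof}

\section{Proofs of Theorems \ref{main} and \ref{families}}

\begin{proposition}\label{F}
Let $k$ be infinite. Then $(F)$ holds if and only if $\widehat A$ has bounded punctured type. If $\widehat A$ is an isolated singularity, these conditions are equivalent to $\widehat A$ having finite CM type.
\end{proposition}

\begin{proof}
We may assume $A$ is complete. If $(F)$ holds, then $A$ is a hypersurface by Theorem \ref{nonhyp}, and it has bounded punctured type by Theorem \ref{hyp}(2).

Conversely, assume bounded punctured type. We argue as in \cite{He}. For $i>d$ the modules $\Omega^ik$ are MCM without free summands. Since $\Omega$ is an equivalence on $\T_0$, they all have the same number of indecomposable summands. So $k$ has bounded Betti numbers, and $A$ is a hypersurface by Lemma \ref{pbw}. Theorem \ref{hyp}(1) now gives $(F)$. For an isolated singularity, Theorem \ref{hyp}(1) and \ref{ann} give finite CM type. Finite CM type trivially implies bounded punctured type.
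\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Necessity in all three parts, and the last sentence of (2), follow from Propositions \ref{necessary} and \ref{F}. For sufficiency, by Theorem \ref{rao} it is enough to show that the modules $A/I$ with $I\in\mathcal C^2_m$ represent finitely many classes in $\T(\widehat A)$.

Put $M_I=\Omega^d(\widehat A/I\widehat A)$, so that $\widehat A/I\widehat A\simeq M_I[d]$. This module is zero or MCM, and $\mu(M_I)\leq m\beta_d(k)$ by Lemma \ref{betti}. If $\widehat A$ has finite CM type, there are finitely many such modules. This proves (1).

If $d=2$, then $e(A/I)=\ell(A/I)$, so $(F)$ suffices. This proves (2). It also proves (3) for $d=2$, since $(F)$ is automatic when $k$ is finite.

Finally let $k$ be finite and $\widehat A$ an isolated singularity. By \ref{ann} there is a system of parameters $\bx$ such that each $M_I$ is a summand of $M_I/\bx M_I$ in $\T(\widehat A)$. The latter modules have boundedly many generators over the finite ring $\widehat A/(\bx)$. So there are finitely many of them, and each has finitely many summands up to isomorphism.
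\end{proof}

\begin{proof}[Proof of Theorem \ref{families}]
By Theorem \ref{nonhyp}, or by Proposition \ref{F} and Theorem \ref{hyp}(2), there are at least $|k|$ modules $L$ of one length $m$ which are pairwise non-isomorphic in $\T$. The MCM modules $\Omega^dL$ are pairwise non-isomorphic and have at most $m\beta_d(k)$ generators. Their indecomposable summands therefore represent at least $|k|$ isomorphism classes and have only finitely many multiplicities.
\end{proof}

\begin{proof}[Proof of Corollary \ref{list}]
By \cite{He,Kn,BGS}, $\widehat A$ has finite CM type exactly when it is regular or a simple hypersurface singularity. For the two displayed rings, the multiplicities of all indecomposable MCM modules are bounded \cite{BGS,LW1}. So all the listed rings satisfy $(L_2)$.

By Theorems \ref{main} and \ref{nonhyp}, it remains to consider a non-isolated singularity $\widehat A=S/(f)$ satisfying $(F)$, where $S=k[[x,y,z]]$. Following \cite{BGS}, we use ideals whose square contains $f$. Let $J\subset S$ be a parameter ideal with $f\in J^2$. The Tate resolution of $S/J$ over $\widehat A$ is nonzero in every degree and has all entries in $J$. So every $\Ext^i_{\widehat A}(S/J,S/J)$ is a nonzero free $S/J$-module, and $\fa(S/J)=J/(f)$. Therefore only finitely many such $J$ have colength at most three.

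Suppose $f\in(x,y,z)^3$. For each of the infinitely many points of $\mathbb P^2$ at which the cubic part of $f$ vanishes, with ideal $(l_1,l_2)$, we may take $J=(l_1,l_2)+(x,y,z)^2$. This is a contradiction. So we may assume $f=x^2+g(y,z)$, where $g$ is zero or has a repeated factor.

If $g\in(y,z)^4$, the ideals $(x,y-\lambda z,z^2)$ with $\lambda\in k$ give a contradiction. Hence in suitable coordinates $g=y^2v$. If $v\in(y,z^2)$, then $g\in(y,z^2)^3$, and the ideals $(x,y-\lambda z^2,z^3)$ give a contradiction. So either $v$ is a unit or $(y,v)=(y,z)$. These are the two displayed rings.
\end{proof}

\section{Proof of Theorem \ref{higher}}

Part (1) follows from Propositions \ref{necessary} and \ref{F}. For part (2) we construct a liaison invariant with values in $k^\times$. It is suggested by Levine's work \cite{Le} on the Grothendieck group of perfect modules over the quadric cone.

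\begin{s}\label{torsion}
Let $\phi,\psi$ be endomorphisms of a finite-dimensional $k$-vector space $V$ such that the kernel of each is the image of the other. Choose complements $V'$ to $\ker\phi$ and $V''$ to $\ker\psi$. Let $\Theta$ be the automorphism of $V$ which equals $\phi$ on $V'$ and inverts $\psi|_{V''}$ on $\ker\phi$. Changing the complements multiplies $\Theta$ by unipotent maps. So we may define
\[
\theta(\phi,\psi)=\det\Theta,\qquad\rho(\phi,\psi)=\rank\phi-\rank\psi.
\]
Choosing compatible complements shows that $\theta$ is multiplicative and $\rho$ is additive on short exact sequences of such pairs. From the definition,
\[
\theta(\psi,\phi)=\theta(\phi,\psi)^{-1},\qquad\theta(\lambda\phi,\lambda\psi)=\lambda^{\rho(\phi,\psi)}\theta(\phi,\psi)\quad(\lambda\in k^\times).
\]
The choice of complements amounts to writing $\phi=\Theta e$ and $\psi=(1-e)\Theta^{-1}$ with $e$ idempotent. The transposed pair has the same form with $\Theta$ transposed. So transposing both maps preserves $\theta$.
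\end{s}

\begin{proof}[Proof of Theorem \ref{higher}(2)]
Let $A=k[[x,y,z,w]]/(xy-zw)$, with the matrix factorization
\[
\phi=\begin{pmatrix}x&z\\w&y\end{pmatrix},\qquad\psi=\begin{pmatrix}y&-z\\-w&x\end{pmatrix}.
\]
Let $L$ have finite length and finite projective dimension. The periodic complex defined by $\phi,\psi$ on $V=L^2$ computes high Tor modules of $L$, so it is exact. Thus \ref{torsion} gives invariants $\theta(L)$ and $\rho(L)$. Conjugation by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ takes the transposed matrices $(\phi^{T},\psi^{T})$ to $(\psi,\phi)$. So the dual $L^\vee=\Hom_k(L,k)\cong\Ext^3_A(L,A)$ satisfies
\[
\theta(L^\vee)=\theta(L)^{-1},\qquad\rho(L^\vee)=-\rho(L).
\]
In particular $\theta(A/\q)^2=1$ and $\rho(A/\q)=0$ for every $\m$-primary Gorenstein ideal $\q$. If $\q$ links a perfect ideal $I$ to $J$, then $J$ is perfect and
\[
0\to(A/J)^\vee\to A/\q\to A/I\to0
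\]
is exact. Hence $\theta(A/I)^2=\theta(A/J)^2$.

Let $P=(x,z)\cong\coker\psi$. Dutta, Hochster and McLaughlin \cite{DHM} constructed a module $L$ of finite length and finite projective dimension with $\sum_i(-1)^i\ell\Tor_i^A(L,A/P)=-1$. Since $P$ is MCM, this sum equals $\ell(L)-\ell(P\otimes L)=-\rho(L)/2$. So $\rho(L)=2$.

Lemma \ref{toideal}(1) gives an exact sequence $0\to L\to A/I\to A/Q^{n-1}\to0$ with $Q$ a parameter ideal. The last term is filtered by copies of $A/Q$. So $I$ is perfect and $\rho(A/I)=2$. Let $I_\lambda$ be the image of $I$ under the automorphism which multiplies all four variables by $\lambda\in k^\times$. These ideals have the same colength, and
\[
\theta(A/I_\lambda)^2=\lambda^{-4}\theta(A/I)^2.
\]
So they lie in infinitely many liaison classes.
\end{proof}

For part (3) we need two lemmas. The first is a form of the filtration criterion of \cite{CDH}; see also \cite{So}.

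\begin{lemma}\label{cone}
Let $R$ be a Gorenstein local ring of dimension at least two. Let $I,\q$ be CM ideals of codimension two with $R/\q$ Gorenstein, and let
\[
R/\q\to R/I\to Y\to(R/\q)[1]
\]
be a triangle in $\T(R)$. Then $Y\simeq R/I'$ for a CM ideal $I'$ of codimension two which is joined to $I$ by an even number of links through ideals with Gorenstein quotient, not necessarily perfect.
\end{lemma}

\begin{proof}
A generator of $\Ext^1_R(\q,R)\cong R/\q$ gives $0\to R\to E\to\q\to0$ with $E$ MCM. Apply Lemma \ref{toideal}(1) to $N=R/I$ with $n$ large. The resulting ideal needs at least $n-1$ generators and is evenly linked to $I$ by Theorem \ref{rao}. So we may assume $\mu(I)>\mu(E)$.

Shifting the triangle, we obtain a homomorphism $g\colon E\to I$ with cone $Y[-1]$. The form $\det$ of \ref{bourbaki} identifies $E$ with $E^*$, since both are reflexive and the map is bijective at small primes. So $g=\det(s_0,-)$ for some $s_0\in E$. Adding an element of $IE$ to $s_0$ changes $g$ by a map factoring through a free module. By Lemma \ref{basic} we may therefore assume that $s_0$ is good.

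Let $\q'=g(E)\subsetneq I$. By \ref{bourbaki}, $\q'$ is CM of codimension two and $0\to R\to E\to\q'\to0$ is exact. Thus $\Ext^1_R(\q',R)$ is cyclic, so $R/\q'$ is Gorenstein. Moreover $I/\q'\simeq Y[-1]$. Link $I$ by $\q'$ to an ideal $J$, and link $J$ by a complete intersection $Q\subsetneq J$ to an ideal $I'$. By \ref{link},
\[
I'/Q\cong\Ext^2_R(R/J,R)\cong I/\q'.
\]
Hence $R/I'\simeq(I'/Q)[1]\simeq Y$.
\end{proof}

Now let $A$ be regular and contain a field. Let $\mathcal A^c$ be the category of modules of codimension at least $c$. By the Artin-Rees lemma, $D^b(\mathcal A^c)$ is a full subcategory of $D^b(\operatorname{mod}A)$.

\begin{lemma}\label{generate}
The quotients $A/Q$ by complete intersections of codimension $c$ generate $D^b(\mathcal A^c)$ under shifts, cones and isomorphisms, without taking direct summands.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the subcategory they generate. For $N\in\mathcal A^c$, choose such a $Q$ inside $\operatorname{ann}N$. Since $N$ has a finite free resolution, $N\otimes^{\mathbf L}_AA/Q$ lies in $\mathcal K$. It is also a Koszul complex on $N$ with zero differential, so it has $N$ as a summand. It follows that $\mathcal K$ is dense: every object is a summand of an object of $\mathcal K$. By Thomason's theorem \cite[Theorem 2.1]{Th}, a dense strictly full triangulated subcategory is determined by its image in the Grothendieck group. So it suffices to show that the classes $[A/Q]$ generate $K_0(\mathcal A^c)$.

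This is a known consequence of Gersten's conjecture, and we recall the argument. The conjecture says that each inclusion $\mathcal A^{j+1}\to\mathcal A^j$ induces zero on K-groups. It holds for regular local rings containing a field by Quillen and Panin \cite{Qu,Pa}. By the localization sequence, $K_0(\mathcal A^c)$ is then the group of cycles of codimension $c$. For $c\geq1$ it is generated by the cycles of the modules $A/(\p,f)$, where $\p$ has height $c-1$ and $f\in\m\setminus\p$.

By induction on $c$, starting from $c=0$, we have $[A/\p]=\sum n_i[A/Q_i]$ for complete intersections $Q_i$ of codimension $c-1$. By prime avoidance we can change $f$ modulo $\p$ so that it is regular on every $A/Q_i$. Intersecting with $f$ gives $[A/(\p,f)]=\sum n_i[A/(Q_i,f)]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{higher}(3)]
Let $I,J$ be CM ideals of codimension $c$. By Lemma \ref{generate}, $A/I$ and $A/J$ are built from finitely many complete intersections $A/Q_1,\dots,A/Q_s$. The construction uses finitely many shifts, cones of chain maps, and quasi-isomorphisms of bounded complexes over $\mathcal A^c$. All the modules involved are killed by a single complete intersection $Q_0$ of codimension $c$. So the construction takes place in $D^b(\operatorname{mod}A/Q_0)$.

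For $0\leq i\leq s$, choose generators $q_{i1},\dots,q_{ic}$ of $Q_i$ such that the products $x_j=\prod_iq_{ij}$ form a regular sequence $\bx$. This is done by induction on $j$: take $q_{ij}\in Q_i$ outside $\m Q_i+(q_{i1},\dots,q_{i,j-1})$ and outside the associated primes of $(x_1,\dots,x_{j-1})$. Call the ideals $(q_{i_11},\dots,q_{i_cc})$ \emph{mixed}. They are complete intersections, and they include the $Q_i$.

If $ab,y_2,\dots,y_c$ is a regular sequence with $a,b\in\m$, then
\[
0\to A/(b,y_2,\dots,y_c)\xrightarrow{a}A/(ab,y_2,\dots,y_c)\to A/(a,y_2,\dots,y_c)\to0
\]
is exact. Applying this repeatedly, we see that $A/(\bx)$ has a filtration whose factors are quotients by mixed ideals. Any prescribed one can be placed at the top, or at the bottom.

Put $R=A/(x_3,\dots,x_c)$. Let $\mathcal F\subseteq\T(R)$ consist of the iterated extensions of the quotients by mixed ideals, together with zero. Since $A/(\bx)\simeq0$ in $\T(R)$, the filtrations above show that $(A/Q)[1]$ and $(A/Q)[-1]$ lie in $\mathcal F$ for every mixed $Q$. So $\mathcal F$ is closed under shifts and extensions, and is triangulated. As $(\bx)\subseteq Q_0$, it contains $A/I$ and $A/J$.

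By the octahedral axiom there are triangles
\[
F_i\to Y_{i-1}\to Y_i\to F_i[1]\qquad(1\leq i\leq n)
\]
in $\T(R)$, with $Y_0=A/I$, $Y_n=0$, and each $F_i$ the quotient by a mixed ideal. Each $F_i$ is a Gorenstein quotient of $R$ of codimension two. Applying Lemma \ref{cone} $n$ times, we join $IR$ by an even number of links to a CM ideal $I'$ of codimension two with $R/I'\simeq0$. In the same way we join $JR$ to an ideal $J'$ with $R/J'\simeq0$. By Theorem \ref{rao}, $I'$ and $J'$ are evenly linked.

Finally, take the preimages in $A$ of all these ideals. The linking ideals have Gorenstein quotients, and they are perfect because $A$ is regular. So $I$ and $J$ are evenly linked in $A$.
\end{proof}

\end{document}
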